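# Random Hierarchical Potentials: Anderson Localization on a Strictly Ergodic Subshift of Nearly Linear Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schrödinger operators generated by strictly ergodic aperiodic subshifts are the standard models of one-dimensional quasicrystals. They have no absolutely continuous spectrum, and their spectrum is expected to be singular continuous as a rule. We show that they can instead be completely localized. For every nonzero coupling constant, we construct a binary strictly ergodic subshift in which *every* element yields pure point spectrum with uniformly, exponentially localized eigenfunctions. Its complexity is $p(N)=O(N\log^5N)$. This is optimal up to the power of the logarithm: if $\sum_N1/p(N)=\infty$, then almost surely there is no exponentially decaying eigenfunction. The construction adapts the random hierarchical association of blocks that Dębowski introduced in information theory.

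## 1 Main ideas and results

Fix a real number $\lambda\neq0$. For $\omega\in\{0,1\}^{\mathbb Z}$, consider the operator
$$(H_\omega\psi)(x)=\psi(x+1)+\psi(x-1)+\lambda\omega_x\psi(x)$$
on $\ell^2(\mathbb Z)$. Its spectrum lies in $I:=[-2-|\lambda|,\,2+|\lambda|]$. Writing $\Psi(x)=(\psi(x),\psi(x-1))^T$, the equation $H_\omega\psi=E\psi$ becomes
$$\Psi(x+1)=T_{\omega_x}\Psi(x),\qquad T_a=\begin{pmatrix}E-\lambda a&-1\\1&0\end{pmatrix}.$$

A subshift $\Omega\subset\{0,1\}^{\mathbb Z}$ is a nonempty closed shift-invariant set. It is *strictly ergodic* if it is minimal and carries a unique invariant probability measure. Its *complexity* $p(N)$ is the number of words of length $N$ occurring in it. The Lyapunov exponent of an ergodic measure $\mu$ is
$$L(E):=\lim_{N\to\infty}\frac1N\int\log\|T_{\omega_N}\cdots T_{\omega_1}\|\,d\mu(\omega).$$
Logarithms are natural. We study the following property.

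**Definition 1** (after [14]). A subshift $\Omega$ is *uniformly localized* if there are $C,\kappa>0$ such that, for every $\omega\in\Omega$, the operator $H_\omega$ has an orthonormal basis of eigenfunctions $\psi_k$ with
$$|\psi_k(x)|\le Ce^{-\kappa|x-x_k|}\qquad\text{for some centers }x_k\in\mathbb Z.$$

What is known about minimal aperiodic subshifts points away from localization. Absolutely continuous spectrum never occurs [20, 21]. Eigenvalues are absent for all Sturmian sequences [11] and for generic elements of palindromic subshifts [17]. Under Boshernitzan's condition, the Lyapunov exponent vanishes on the spectrum, which has zero Lebesgue measure [12]. The resulting expectation, surveyed in [7, 8], is singular continuous spectrum on a set of zero measure.

Avila, Damanik, and Zhang [2] showed that the second half of this expectation can fail. They disproved Simon's subshift conjecture by constructing minimal aperiodic subshifts whose spectrum has positive measure. Our problem concerns the first half: *can the operators of a strictly ergodic subshift have point spectrum, and can they exhibit Anderson localization?* We know of no earlier example with even one eigenvalue.

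The closest localization results concern other classes of potentials. Independent random letters give localization almost surely [5], but the full shift is not minimal and this localization is not uniform [14]. Uniform localization holds for certain limit-periodic potentials at large coupling [22, 9], but these take infinitely many values.

Two general results show how much complexity localization requires. The first rests on counting windows, as does the study of the density of states in [2].

**Theorem 1.** *Let $\Omega$ be a subshift. Let $F(C,\kappa)$ be the set of $E$ such that $H_\omega\psi=E\psi$ for some $\omega\in\Omega$ and some real unit vector $\psi$ with $|\psi(x)|\le Ce^{-\kappa|x|}$. Then $F(C,\kappa)$ is compact. There are constants $C_1,C_2$ such that, for every $r\ge1$, it is covered by $C_1p(2r+1)$ intervals of length $C_2e^{-2\kappa r}$.*

**Proof.** The unit vectors obeying the bound form a compact subset of $\ell^2(\mathbb Z)$. Since $\Omega$ is compact, so is $F(C,\kappa)$. Split these vectors into $C_1$ classes of diameter at most $1$, so that $\langle\psi,\psi'\rangle\ge1/2$ within a class. Suppose that $\psi,\psi'$ lie in one class and that $\omega,\omega'$ agree on $[-r,r]$. Then
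$$(E-E')\langle\psi,\psi'\rangle=\lambda\sum_{|x|>r}(\omega_x-\omega'_x)\psi(x)\psi'(x)=O(e^{-2\kappa r}).$$
Hence one interval suffices for each class and each word of length $2r+1$. ∎

The second result combines this cover with a standard capacity argument, cf. [23].

**Theorem 2.** *Suppose that $\sum_N1/p(N)=\infty$, and let $\mu$ be an ergodic measure on $\Omega$. Then for $\mu$-almost every $\omega$, the operator $H_\omega$ has no exponentially decaying eigenfunction.*

**Proof.** Let $\nu$ be the density of states, that is, the $\mu$-average of the spectral measure of $\delta_0$. The Thouless formula [6] states that $\int\log|E-E'|\,d\nu(E')=L(E)\ge0$ for all $E$. Hence
$$\iint\log\frac{|I|}{|E-E'|}\,d\nu(E)\,d\nu(E')<\infty .$$
Put $F=F(C,\kappa)$. Theorem 1 and the Cauchy–Schwarz inequality give
$$(\nu\times\nu)\{|E-E'|\le C_2e^{-2\kappa r}\}\ge\frac{\nu(F)^2}{C_1p(2r+1)}.$$
The left side is summable over $r$, by the preceding integral bound. Since $p$ is nondecreasing, $\sum_r1/p(2r+1)=\infty$, and so $\nu(F)=0$. By shift invariance, the spectral projection of $H_\omega$ on $F$ vanishes almost surely. It remains to take the union over integer values of $C$ and $1/\kappa$. ∎

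In particular, localization is impossible when $p(N)=O(N\log N)$. We will show that a few more logarithms suffice.

Our method comes from Dębowski's random hierarchical association (RHA) processes [13]. There, a small pool of blocks is formed at each level by randomly concatenating blocks from the previous pool. The pool sizes bound the complexity, while the random choices make it unlikely that a block repeats nearby. We strengthen the absence of repeats to a spectral property: *no two disjoint pairs of neighboring blocks in a pool resonate at the same energy*. Because the pools are small, this can be arranged for the whole pool at once. That is why the conclusion holds for every element of the subshift.

Several other ideas are borrowed. The induction with one resonant region per box is multiscale analysis [16, 15]. Letters left undecided until a later scale resemble the free sites of [3]. Bounding the number of intervals of bad energies by a polynomial degree is used in [19]. Hierarchical constructions of limit-periodic potentials appear in [1] and, with randomization, in [10].

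The construction has two integer parameters, $D\ge4$ and $\ell_0\ge10$. Put
$$m_n=\lceil(\log\ell_n)^{5/2}\rceil,\qquad \ell_{n+1}=m_n\ell_n,\qquad M_n=Dm_n .$$

**Step 1.** The pool of level $n$ consists of $4M_n$ words $Y^n_{j,\alpha}$ of length $\ell_n$, where $j\in\mathbb Z/M_n\mathbb Z$ and $\alpha\in\{0,1\}^2$. The word $Y^n_{j,\alpha}$ consists of its *label* $\alpha$ followed by a *tail* that does not depend on $\alpha$. At level $0$, all letters of all $M_0$ tails are independent fair bits. Given level $n$, write $m=m_n$ and define
$$Y^{n+1}_{J,\alpha}=Y^n_{Jm+1,\,\alpha}\;Y^n_{Jm+2,\,Z_{n,J,2}}\cdots Y^n_{Jm+m,\,Z_{n,J,m}},\qquad J\in\mathbb Z/M_{n+1}\mathbb Z .$$
Here the $Z_{n,J,i}$ are new independent uniform elements of $\{0,1\}^2$. The indices are well defined because $M_n$ divides $mM_{n+1}$.

**Step 2.** Let $s_n=\ell_0+\dots+\ell_{n-1}$. The interval $[s_n+j\ell_n,\,s_n+(j+1)\ell_n)$ is called *block $j$ of level $n$*. Let $\mathcal C_n$ be the set of sequences that carry a word $Y^n_{j,\alpha_j}$ on block $j$ for every $j\in\mathbb Z$, with arbitrary labels $\alpha_j$. By Step 1, $\mathcal C_{n+1}\subset\mathcal C_n$. The elements of $\mathcal C_n$ differ only on the label sites $s_n+\{0,1\}+\ell_n\mathbb Z$, whose distance from the origin tends to infinity. Hence $\bigcap_n\mathcal C_n$ consists of a single sequence $\sigma$.

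**Definition 2.** The *RHA subshift* is the closure of the shift orbit of $\sigma$.

The following is our main result.

**Theorem 3.** *For every $\lambda\neq0$ there is $D$ such that, for all sufficiently large $\ell_0$, the RHA subshift $\Omega$ has the following properties with probability at least $1-2/\ell_0$.*

1. *$\Omega$ is strictly ergodic and $p(N)=O(N\log^5N)$.*
2. *$\Omega$ is uniformly localized. In particular, it is aperiodic and every $H_\omega$, $\omega\in\Omega$, has pure point spectrum.*
3. *The Lyapunov exponent satisfies $\inf_{E\in I}L(E)>0$.*
4. *The spectrum of every $H_\omega$, $\omega\in\Omega$, has Hausdorff dimension zero.*

The sequence $\sigma$ is a regular Toeplitz sequence, so $\Omega$ is measurably isomorphic to an odometer. Localization therefore does not need positive entropy, mixing, or large coupling. We note two limitations. The subshift depends on $\lambda$, and we do not determine the exact complexity threshold between Theorems 2 and 3.

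Theorem 3 also rules out quantum transport.

**Theorem 4.** *For the subshift of Theorem 3 there are $C',\kappa'>0$ such that*
$$\sup_{\omega\in\Omega}\ \sup_{t\in\mathbb R}\ |\langle\delta_x,e^{-itH_\omega}\delta_y\rangle|\le C'e^{-\kappa'|x-y|}.$$

**Proof.** We follow [14]. Choose $R$ so that each $\psi_k$ has at least half of its squared norm within distance $R$ of $x_k$. By Bessel's inequality, at most $4R+2$ eigenfunctions share a center. Hence the left side is at most $(4R+2)C^2\sum_ze^{-\kappa|x-z|-\kappa|y-z|}$. ∎

The rest of the paper proves Theorem 3. Section 2 fixes the constants and defines the events of no repeat. Section 3 collects facts on transfer matrices. Section 4 passes from one level to the next at a fixed energy, and Section 5 treats all energies simultaneously. Section 6 derives the decay of solutions, and Section 7 completes the proof.

## 2 Auxiliary notations

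We use the following published result. It is the uniform form of the theorems of Furstenberg and Le Page; see [24] and [4, Sections 2–3].

**Theorem 5.** *Let $A_N=T_{a_N}\cdots T_{a_1}$, where the $a_i$ are independent fair bits. There is a continuous function $L_B:I\to(0,\infty)$ with the following property. For every $\varepsilon>0$ there are $C,c>0$ such that, for all $N$, all $E\in I$, and all unit vectors $v$,*
$$P\left(\left|N^{-1}\log\|A_Nv\|-L_B(E)\right|\ge\varepsilon\right)\le Ce^{-cN}.$$

Choose $\Gamma\ge1$ with $\|T_a\|=\|T_a^{-1}\|\le e^\Gamma$ for all $a\in\{0,1\}$ and $E\in I$. Put
$$\gamma=\tfrac18\min_IL_B,\qquad\rho=\Gamma/\gamma\ge8,\qquad K=\lceil2\rho\rceil+1,\qquad D=\lceil71\rho K\rceil .$$
These constants depend only on $\lambda$. Further, put
$$t_n=\lceil14\log\ell_n\rceil,\qquad q_n=\lceil\rho(t_n+1)\rceil,$$
$$\gamma_0=2\gamma,\qquad\gamma_{n+1}=\gamma_n-\frac{2\Gamma(q_n+3)}{m_n}.$$
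We have $q_n/m_n=O((\log\ell_n)^{-3/2})$ and $\log\ell_n\ge\log\ell_0+n$. Hence, for large $\ell_0$ and all $n$,
$$\gamma\le\gamma_n\le\Gamma,\qquad\ell_{n+1}\le\ell_n^{4/3},\qquad2^{12}M_n^2\le\ell_n. \tag{1}$$
From now on $\ell_0$ is sufficiently large in terms of $\lambda$.

*Point $j$ of level $n$* is the site $s_n+j\ell_n$, which is the first site of block $j$. Let $\omega\in\mathcal C_n$, and let $\psi$ be a nonzero real solution of $H_\omega\psi=E\psi$, not necessarily square summable. Write
$$\Psi_j=\Psi(s_n+j\ell_n),\qquad h_j=\log\|\Psi_j\| .$$
*Step $j$* is the difference $h_{j+1}-h_j$. Its absolute value is at most $\Gamma\ell_n$. We call it a *rise* if it exceeds $\gamma_n\ell_n$, and a *fall* if it is less than $-\gamma_n\ell_n$.

Let $\mathcal S^n_j$ be the set of $E\in I$ for which some $\omega\in\mathcal C_n$ and some nonzero real solution satisfy
$$\|\Psi_{j-1}\|^2+\|\Psi_{j+1}\|^2\le2e^{2\gamma_n\ell_n}\|\Psi_j\|^2. \tag{2}$$
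This set depends only on the tails with indices $j-1$ and $j$. For a given energy $E$, point $j$ is *singular* if $E\in\mathcal S^n_j$, and *regular* otherwise. By (2), every nonzero real solution for every $\omega\in\mathcal C_n$ obeys the following rule:
$$\text{if point $j$ is regular, then step $j$ is a rise or step $j-1$ is a fall.} \tag{3}$$
Thus a run of steps separated by regular points consists of some falls, then at most one step that is neither a fall nor a rise, then some rises.

The *event of no repeat* at level $n$ is
$$\mathcal N_n:=\left(\mathcal S^n_j\cap\mathcal S^n_{j'}=\emptyset\ \text{ whenever }\ j-j'\notin\{-1,0,1\}+M_n\mathbb Z\right).$$
On $\mathcal N_n$, each energy has at most two singular points modulo $M_n$, and if there are two, they are adjacent.

## 3 Transfer matrices

We begin with the bound that starts the induction.

**Proposition 1.** *For every $E\in I$ and every $j$, we have $P(E\in\mathcal S^0_j)\le16\ell_0^{-3}$.*

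**Proof.** Choose the labels of blocks $j-1$ and $j$ uniformly at random. There are 16 choices, so it suffices to show that (2) then has a nonzero solution with probability at most $\ell_0^{-3}$.

Write $\ell=\ell_0$ and $L=L_B(E)\ge8\gamma$. The transfer matrices $A_-$ and $A_+$ of the two blocks are independent copies of $A_\ell$. Let $u$ be a unit vector most contracted by $A_-^{-1}$. It is independent of $A_+$. By Theorem 5, outside an event of probability $O(e^{-c\ell})$,
$$\|A_-^{-1}\|=\|A_-\|\ge e^{(L-\gamma)\ell},\qquad\|A_+u\|\ge e^{(L-\gamma)\ell},\qquad\|A_+\|\le2e^{(L+\gamma)\ell}.$$

Suppose that a unit vector $\Psi_j=au+bu^\perp$ satisfies (2). Then $\|A_-^{-1}\Psi_j\|$ and $\|A_+\Psi_j\|$ are at most $\theta:=\sqrt2e^{2\gamma\ell}$. The vectors $A_-^{-1}u$ and $A_-^{-1}u^\perp$ are orthogonal, so $|b|\le\theta e^{-(L-\gamma)\ell}$. In particular $|a|\ge1/2$. For large $\ell$ we obtain
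$$\|A_+\Psi_j\|\ge\tfrac12e^{7\gamma\ell}-2\theta e^{2\gamma\ell}>\theta,$$
which is a contradiction. ∎

At higher levels, the only new randomness lies in the labels. The next statement shows that a two-letter label always affects the direction of a solution. For nonzero $u,v\in\mathbb R^2$, put $d(u,v)=|\det(u,v)|/(\|u\|\|v\|)$.

**Proposition 2.** *There is $c_0=c_0(\lambda)>0$ with the following property. Let $E\in I$, let $v_{ab}$ be nonzero vectors indexed by $ab\in\{0,1\}^2$, and put $w_{ab}=T_bT_av_{ab}$. Then there are labels $\alpha,\beta$ with $d(v_\alpha,v_\beta)\ge c_0$ or $d(w_\alpha,w_\beta)\ge c_0$.*

**Proof.** By compactness, it suffices to exclude that all these numbers vanish. If they did, there would be $v\neq0$ for which the four vectors $T_bT_av$ are parallel. Since $\det(T_0u,T_1u)=\lambda u_1^2$, the first coordinate of $T_av$ would vanish for both values of $a$. This means that $Ev_1=v_2=(E-\lambda)v_1$, so $v=0$. ∎

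## 4 Bounds for a fixed energy

Throughout this section we fix the pools up to level $n$ and assume $\mathcal N_n$. We also fix $E\in I$ and a point $J$ of level $n+1$. We drop the subscript $n$ from $\ell_n,m_n,q_n,t_n$, and write
$$g=\gamma_n\ell,\qquad B=\Gamma\ell,\qquad\text{so that}\quad B/\rho\le g\le B .$$

Renumber the points of level $n$ so that the points $J-1,J,J+1$ of level $n+1$ become $-m,0,m$. Since $M_n\ge2m+2$, there is $c\in[-m,m-1]$ such that all points strictly between $-m$ and $m$, except possibly $c$ and $c+1$, are regular. We fix such a $c$. It does not depend on the pool of level $n+1$.

A solution is called a *peak* if $-m\le c-q$ and $c+q\le m-1$, steps $c-q,\dots,c-1$ are rises, and steps $c+1,\dots,c+q$ are falls.

**Proposition 3.** *A solution witnessing $E\in\mathcal S^{n+1}_J$ is a peak.*

**Proof.** By (3), each of the two runs of steps $-m,\dots,c-1$ and $c+1,\dots,m-1$ consists of falls, then at most one other step, then rises. Suppose that the solution is not a peak. There are two cases.

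* The first run ends with fewer than $q$ rises. Let $\tau$ be the point where the rises of the second run begin, with $\tau=m$ if there are none.
* The second run begins with fewer than $q$ falls. Let $\tau$ be the point where the falls of the first run end, with $\tau=-m$ if there are none.

In either case, the steps before $\tau$ are falls and the steps after $\tau$ are rises, with at most $q+2$ exceptions. The possible exceptions are the at most $q-1$ steps just mentioned, step $c$, and one further step in each run.

If $\tau\le0$, we add up the steps from $0$ to $m$. If $\tau>0$, we add up those from $-m$ to $0$. This gives
$$\max(h_{-m},h_m)-h_0\ge gm-2B(q+2)=\gamma_{n+1}\ell_{n+1}+2B .$$
But (2) at level $n+1$ bounds the left side by $\gamma_{n+1}\ell_{n+1}+\frac12\log2$. This is a contradiction. ∎

A peak must match the data coming from its left with a decaying direction on its right. Each successive label has a fixed chance of spoiling this match.

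**Proposition 4.** *Conditionally on the fixed pools, $P(E\in\mathcal S^{n+1}_J)\le16\ell_{n+1}^{-3}$.*

**Proof.** Consider the labels of the level-$n$ blocks $-m,\dots,m-1$. All but two of them are independent variables $Z$ from Step 1. The other two are the labels of blocks $J-1$ and $J$ of level $n+1$. At the cost of a factor 16, choose these two uniformly at random as well. Call an assignment of the $2m$ labels *bad* if it admits a peak. By Proposition 3, it suffices to bound the probability of a bad assignment by $\ell_{n+1}^{-3}$.

Let $1\le i\le t$, and fix the labels of all blocks before $c+i$. We claim that at most three values of the label of block $c+i$ extend to a bad assignment.

Suppose that all four values $\alpha$ do. Take corresponding peaks $\psi^\alpha$, normalized by $\|\Psi^\alpha_c\|=1$. Let $v_\alpha=\Psi^\alpha_{c+i}$, and let $w_\alpha$ be the value of $\Psi^\alpha$ two sites later, just after the label. The four potentials agree between points $c-q$ and $c+i$, and transfer matrices have determinant one. Hence
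$$|\det(v_\alpha,v_\beta)|=|\det(\Psi^\alpha_{c-q},\Psi^\beta_{c-q})|\le e^{-2gq}.$$
We also have $\|v_\alpha\|\ge e^{-iB}$ and $gq\ge B(t+1)$. Therefore $d(v_\alpha,v_\beta)\le e^{-2B}$.

The four potentials also agree on the tail of block $c+i$. Step $c+i$ is a fall, because $i\le t\le q$. Hence
$$|\det(w_\alpha,w_\beta)|=|\det(\Psi^\alpha_{c+i+1},\Psi^\beta_{c+i+1})|\le e^{-2g}\|v_\alpha\|\|v_\beta\| .$$
Since $\|v_\alpha\|\le e^{2\Gamma}\|w_\alpha\|$, we get $d(w_\alpha,w_\beta)\le e^{4\Gamma-2g}$. For large $\ell_0$, both bounds are less than $c_0$. This contradicts Proposition 2 and proves the claim.

Revealing the labels from left to right, we conclude that a bad assignment has probability at most
$$(3/4)^t\le\ell^{-4}\le\ell_{n+1}^{-3},$$
where the last inequality follows from (1). ∎

## 5 Probabilities of no repeat

The events $\mathcal N_n$ involve a continuum of energies. We reduce them to finitely many.

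**Proposition 5.** *Each set $\mathcal S^n_j$ is a union of at most $128\ell_n$ closed intervals, possibly degenerate.*

**Proof.** Fix one of the 16 choices of labels for blocks $j-1$ and $j$, and let $A_-$ and $A_+$ be their transfer matrices. Inequality (2) has a nonzero solution exactly when the symmetric matrix
$$S(E)=A_+^TA_++(A_-^{-1})^TA_-^{-1}-2e^{2\gamma_n\ell_n}\,\mathrm{Id}$$
is not positive definite. This means that $\det S(E)\le0$ or $\operatorname{tr}S(E)\le0$. These two functions are polynomials in $E$ of degrees at most $4\ell_n$ and $2\ell_n$. So the condition defines at most $6\ell_n+2\le8\ell_n$ closed subintervals of $I$. ∎

**Proposition 6.** *With probability at least $1-2/\ell_0$, all events $\mathcal N_n$ hold.*

**Proof.** Condition on the pools below level $n$, and assume $\mathcal N_{n-1}$ if $n\ge1$. By Propositions 1 and 4, $P(E\in\mathcal S^n_j)\le16\ell_n^{-3}$ for every $j$ and $E$.

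Let $j-j'\notin\{-1,0,1\}+M_n\mathbb Z$. The sets $\mathcal S^n_j$ and $\mathcal S^n_{j'}$ depend on disjoint pairs of tails, so they are conditionally independent. If they meet, then the left endpoint of a component of one set belongs to the other set. By Proposition 5, this has probability at most
$$2\cdot128\ell_n\cdot16\ell_n^{-3}=2^{12}\ell_n^{-2}.$$
There are at most $M_n^2$ pairs of residues. By (1), the conditional probability that $\mathcal N_n$ fails is therefore at most $1/\ell_n$. Finally, $\sum_n1/\ell_n\le2/\ell_0$. ∎

## 6 Decay of solutions

The remaining arguments are deterministic. For each $n$, the shifts of elements of $\mathcal C_n$ form a closed set, since $\mathcal C_n$ is closed and invariant under the shift by $M_n\ell_n$. Thus every $\omega\in\Omega$ is, for every $n$, a shift of an element of $\mathcal C_n$. We shift the points of level $n$ along with it.

**Proposition 7.** *Assume all events $\mathcal N_n$. Let $\omega\in\Omega$ and $E\in I$, and let $\psi$ be a nonzero, polynomially bounded, real solution of $H_\omega\psi=E\psi$. Then there is $x_0$ such that, for all $x$,*
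$$\|\Psi(x)\|\le e^{6K\gamma\ell_0}\,e^{-\gamma|x-x_0|/2}\,\|\Psi(x_0)\| .$$

**Proof.** Let $x_0$ maximize $\log\|\Psi(x)\|-\gamma|x|/2$. After shifting and normalizing, we may assume that $x_0=0$, $\|\Psi(0)\|=1$, and
$$\log\|\Psi(x)\|\le\gamma|x|/2\qquad\text{for all }x. \tag{4}$$
This already proves the claim for $|x|\le6K\ell_0$. We will show, for every $n$, that
$$\log\|\Psi(x)\|\le-\gamma|x|/2\qquad\text{for }\ 6K\ell_n\le|x|\le6K\ell_{n+1}. \tag{5}$$

Drop the subscript $n$, and now write $g=\gamma\ell$. Rises exceed $g$ and falls are less than $-g$. Number the points of level $n$ so that point $0$ lies in $(-\ell,0]$. By (4) and the bound on the transfer matrices,
$$-(|j|+1)\rho g\le h_j\le(|j|+1)g/2. \tag{6}$$

First, some point $j$ with $|j|<K$ is singular. Otherwise (3), applied from point $0$ outwards, would give
$$\max(h_{-K},h_K)>h_0+Kg\ge(K-\rho)g\ge(K+1)g/2,$$
contrary to (6). By $\mathcal N_n$, all points with $K+1\le|j|\le M-K-1$ are therefore regular.

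Next, put $R=7Km$. We claim that step $j$ is a fall whenever $K\le j\le R$. If it were not, then by (3) all steps $j+1,\dots,M-K-1$ would be rises. With (6), this would give
$$h_{M-K}\ge g\,[\,M-K-R-1-(R+2)\rho\,]\ge g\,(M-5\rho R)>gM/2,$$
where the last inequality uses $D>70\rho K$. This again contradicts (6). The same argument applies on the left of the origin. Hence
$$h_j\le(K+1)g/2-(|j|-K)g\qquad\text{for }K\le|j|\le R+1 .$$

Finally, let $6K\ell\le|x|\le6Km\ell$, and choose a point $j$ within distance $\ell$ of $x$. Then $|j|$ differs from $|x|/\ell$ by at most $2$, so $K\le|j|\le R+1$. Using $\rho\le(K-1)/2$, we obtain
$$\log\|\Psi(x)\|\le h_j+\rho g\le-\gamma|x|+(2K+2)g\le-\gamma|x|+3K\gamma\ell\le-\gamma|x|/2 .$$
This proves (5). ∎

## 7 Main result

**Proof of Theorem 3.** Take $D$ and $\ell_0$ as in Section 2. By Proposition 6, we may assume all events $\mathcal N_n$.

1. Outside the label sites of level $n$, the sequence $\sigma$ is periodic with period $M_n\ell_n$. These sites have density $2/\ell_n\to0$, and each site of $\mathbb Z$ is a label site for only finitely many $n$. Thus $\sigma$ is a regular Toeplitz sequence. The orbit closure of such a sequence is strictly ergodic [18].

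   Let $\ell_n<N\le\ell_{n+1}$. A window of length $N$ contains at most two label sites of level $n+1$. Its content is determined by these letters and by its position modulo $M_{n+1}\ell_{n+1}$. Hence, by (1),
   $$p(N)\le4M_{n+1}\ell_{n+1}\le4Dm_nm_{n+1}N=O(N\log^5N).$$

2. Let $\omega\in\Omega$. Schnol's theorem (see [8]) states that the spectral measures of $H_\omega$ are supported on the energies admitting a nonzero polynomially bounded solution. By Proposition 7, each such energy in $I$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum is pure point.

   For a normalized real eigenfunction we have $\|\Psi(x_0)\|\le1$. Thus Proposition 7 gives Definition 1 with $C=e^{6K\gamma\ell_0}$ and $\kappa=\gamma/2$. Periodic potentials have no eigenvalues, so $\Omega$ is aperiodic.

3. Fix $E\in I$ and let $N=\ell_{n+1}$. By $\mathcal N_n$, the sites $x$ for which $[x,x+N)$ contains a singular point of level $n$ have density at most $(N+\ell_n)/(DN)\le1/4$.

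   Every other window $[x,x+N)$ of $\sigma$ consists of $m_n-1$ complete blocks of level $n$ and $\ell_n$ further sites. Choose a solution whose step across the first complete block is nonnegative, which is possible because transfer matrices have norm at least one. By (3), the next $m_n-2$ steps are rises. So the logarithm of the norm of the transfer matrix of the window is at least $(m_n-2)\gamma\ell_n-\Gamma\ell_n$.

   For the remaining windows this logarithm is nonnegative. Averaging over $x$ by unique ergodicity, dividing by $N$, and letting $n\to\infty$, we obtain $L(E)\ge3\gamma/4$.

4. Shift the center of an eigenfunction to the origin. This shows that every eigenvalue of $H_\omega$ lies in the compact set $F(C,\kappa)$ of Theorem 1. The spectrum is the closure of the set of eigenvalues, so it lies there too. By Theorem 1 and claim 1, it is covered, for every large $r$, by $O(r\log^5r)$ intervals of length $O(e^{-\gamma r})$. Hence its Hausdorff dimension is zero. ∎
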